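\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Nodes in deformations of hypersurface singularities]
{A linear lower bound for the number of nodes in deformations of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S30, 14B07, 14J17, 13H15}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Every isolated hypersurface singularity in $\CC^n$ with Milnor number $\mu$
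deforms to a hypersurface with at least $\mu/(3^n n!)$ nodes. The constant is
optimal up to the factor $3^n$. Every hypersurface in $\PP^n$ with isolated
singularities of total Milnor number $\mu$ is a limit of nodal hypersurfaces of
the same degree with at least $\mu/((9n)^n n!)$ nodes. For any fixed
singularity $g$, we also determine, up to a constant depending only on $g$, how
many copies of $g$ can occur in one fibre of a deformation of a given
singularity.
\end{abstract}

\maketitle

\section{\bf Introduction}

The ground field is $\CC$, and $n\ge2$. Let $f:(\CC^n,0)\to(\CC,0)$ have an
isolated critical point, with Milnor number $\mu(f)$. Denote by $\delta(f)$ the
largest number of nodes (ordinary double points) on one fibre of an arbitrarily
small deformation of $\{f=0\}$. When $n=2$ this is the classical delta
invariant. Milnor's formula $2\delta=\mu+b-1$, where $b$ is the number of
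branches, then gives $\delta(f)\ge\mu(f)/2$; see \cite{Mi}, \cite{GLS}.

The study of $\delta(f)$ in higher dimensions goes back to Teissier \cite{Te}.
Upper bounds come from semicontinuity. One has $\delta(f)\le\mu(f)$, and the
results of Varchenko \cite{Va} and Steenbrink \cite{St} on the spectrum give
finer estimates. Lower bounds need constructions, and those available for
$n\ge3$ use a special form of $f$. Examples are the Chebyshev type polynomials
of Chmutov \cite{Ch} and the deformations that Shustin \cite{Sh} builds from
Newton diagrams. Recently Ciliberto--Galati \cite{CG} and Kloosterman \cite{Kl}
studied the projective version of the question: how many nodes can the
hypersurfaces degenerating to a given singular hypersurface have? Their lower
bounds concern ordinary multiple points and close relatives of them.

In this paper we settle the order of magnitude in both problems, with {\it no}
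assumption on the isolated singularities. In every dimension the answer is the
Milnor number, up to a constant depending only on $n$. We know of no earlier
lower bound of this order which holds for all isolated singularities when
$n\ge3$.

For curves, nodes are produced by perturbing a parametrization. That method is
not available in higher dimensions. We instead choose many points near the
origin at which $f$ and $df$ are $O(t)$, and subtract from $f$ a polynomial with
the same $1$-jets at those points. The difficulty is that the points collide as
$t\to0$, so the interpolating polynomial need not be small.

To control it, we place the points on general arcs through the exceptional
divisors of a log resolution of the Jacobian ideal. The growth of the Lagrange
polynomials is then governed by the fractional integral closures of this ideal.
Lech's inequality shows that at least $s^n\mu/n!$ points can be used while the
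Lagrange polynomials remain $o(t^{-s})$. Hermite's cubic $3L^2-2L^3$ turns
interpolation of values into interpolation of $1$-jets, and this leads to the
choice $s=1/3$.

Here are the main results.

\begin{thm}\label{Th1}
Let $f:(\CC^n,0)\to(\CC,0)$ have an isolated critical point.
\begin{enumerate}
\item[\rm(1)] We have
\[
\frac{\mu(f)}{3^n\,n!}\ \le\ \delta(f)\ \le\ \mu(f).
\]
\item[\rm(2)] If $\delta(f)\ge c\,\mu(f)$ for all such $f$, then $c\le1/n!$.
\end{enumerate}
\end{thm}

Let $X\subset\PP^n$ be a hypersurface of degree $d$ with isolated
singularities, and let $\mu(X)$ be the sum of their Milnor numbers. As in
\cite{Kl}, let $\delta_X$ be the largest $k$ such that $X$ is a limit of
hypersurfaces of degree $d$ with $k$ nodes and no other singularities. In the
next result the hypersurfaces of degree $d$ are not required to induce versal
deformations of the singularities of $X$.

\begin{thm}\label{Th2}
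For every hypersurface $X\subset\PP^n$ with isolated singularities,
\[
\frac{\mu(X)}{(9n)^n\,n!}\ \le\ \delta_X\ \le\ \mu(X).
\]
\end{thm}

The node may be replaced by any isolated singularity $g$ in $n$ variables. Let
$\delta_g(f)$ be the largest number of points of type $g$ on one fibre of an
arbitrarily small deformation of $\{f=0\}$. Substituting the jets of $f$ into
the equations of the closure of the contact orbit of $g$ gives an ideal
$\fa_g(f)$ of $\OO=\CC\{x_1,\dots,x_n\}$; see \ref{notation}. For the node it is
the Tjurina ideal.

\begin{thm}\label{Th3}
For every isolated hypersurface singularity $g$ there is a constant $c_g>0$
such that, for every $f$ as in Theorem \ref{Th1},
\[
c_g\,\dim\OO/\fa_g(f)\ \le\ \delta_g(f)\ \le\ \dim\OO/\fa_g(f).
\]
\end{thm}

We can also say exactly which types behave like the node. Recall that $A_j$ is
the singularity $x_1^{j+1}+x_2^2+\dots+x_n^2$.

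\begin{thm}\label{Th4}
For every $j\ge1$ there is a constant $c_{n,j}>0$ such that
\[
\delta_{A_j}(f)\ge c_{n,j}\,\mu(f)\qquad\text{whenever }\mu(f)>j^n.
\]
If $g$ is not of type $A_j$ for any $j$, then there are germs $f$ with
arbitrarily large Milnor number and $\delta_g(f)=0$.
\end{thm}

\begin{rem}
(1) By openness of versality, the singular points of a nearby fibre can be
smoothed independently. So every $k\le\delta(f)$ occurs as the number of nodes
of a nearby fibre with no other singularities.

(2) We do not obtain an exact formula for $\delta(f)$, nor the best constant in
Theorem \ref{Th1}. The case of curves and Theorem \ref{Th1} (2) suggest the
following value, which we leave open.
\end{rem}

\begin{conj}
One always has $\delta(f)\ge\mu(f)/n!$.
\end{conj}

\begin{setup}\label{notation}{\bf Terminology and Notation.}

Let $\fm$ be the maximal ideal of $\OO$. For an $\fm$-primary ideal $\fa$, we
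write $\ell(\fa)=\dim\OO/\fa$ for its colength, $e(\fa)$ for its
Hilbert--Samuel multiplicity, and $\overline{\fa}$ for its integral closure.
We put $\ell(\OO)=e(\OO)=0$. The Jacobian ideal is
$J(f)=(\partial_1f,\dots,\partial_nf)$, so that
$\mu(f)=\ell(J(f))=e(J(f))$.

Let $P_r$ be the space of polynomials of degree at most $r$ in $n$ variables,
with any fixed norm. The {\it jet} $j^rF(p)\in P_r$ is the Taylor polynomial of
$\xi\mapsto F(p+\xi)$. Estimates involving the real parameter $t>0$ refer to
$t\to0$. Their implied constants may depend on everything except $t$.

A point of a hypersurface has {\it type} $g$ if the germ there is isomorphic to
$(\{g=0\},0)$. The precise meaning of $\delta_g(f)\ge k$ is that every
sufficiently small representative of the semiuniversal deformation of $\{f=0\}$
has a fibre with $k$ points of type $g$. Thus $\delta=\delta_{A_1}$. For
versality and finite determinacy we refer to \cite{GLS}.

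Given $g$, fix $r$ such that $g$ is $r$-determined for contact equivalence. For
$A_j$ we take $r=j+1$. Let $\Sigma_g\subset P_r$ be the closure of the set of
$r$-jets of germs contact equivalent to $g$. That set is an orbit of an
algebraic group, so its Zariski and Euclidean closures agree. The variety
$\Sigma_g$ is a cone. If $Q_1,\dots,Q_N$ are homogeneous generators of its
ideal, we set
\[
\fa_g(f)=\bigl(Q_1(j^rf(x)),\dots,Q_N(j^rf(x))\bigr)\subset\OO .
\]
The zeros of this ideal are singular points of $\{f=0\}$. Hence it is either
$\fm$-primary or equal to $\OO$.
\end{setup}

\section{\bf Preliminary results}

Let $\fa$ be an $\fm$-primary ideal. Take a log resolution $\pi:Y\to B$ of
$\fa$ over a neighbourhood $B$ of $0$, which is an isomorphism over
$B\setminus\{0\}$. Write $\fa\OO_Y=\OO_Y(-\sum a_jE_j)$, with $E_j$ prime and
$a_j\ge1$. For $h\in\OO$ and $s>0$ put
\[
\nu(h)=\min_j\frac{\ord_{E_j}(h\circ\pi)}{a_j},
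\qquad
\fa_s=\{h\in\OO\mid\nu(h)\ge s\}.
\]
Each $\fa_s$ is an $\fm$-primary ideal, and $\nu(hh')\ge\nu(h)+\nu(h')$.

We shall use the following known facts. For (1) and (2) see \cite{LT} and
\cite{HS}. Assertion (3) is Lech's inequality \cite{Le}. Assertion (4) is the
Minkowski inequality of Teissier and Rees--Sharp \cite{RS}.

\begin{lem}\label{facts}
Let $\fa$ and $\fb$ be $\fm$-primary ideals and $p\ge1$ an integer.
\begin{enumerate}
\item[\rm(1)] We have $\fa_p=\overline{\fa^p}$. Also, $h\in\overline{\fa}$ if
and only if $\ord\gamma^*h\ge\ord\gamma^*\fa$ for every non-constant
holomorphic arc $\gamma:(\CC,0)\to(\CC^n,0)$.
\item[\rm(2)] We have $\ell(\fa)\le e(\fa)=e(\overline{\fa})$ and
$e(\fa^p)=p^ne(\fa)$. If $\fb\subset\fa$, then $e(\fb)\ge e(\fa)$.
\item[\rm(3)] $e(\fa)\le n!\,\ell(\fa)$.
\item[\rm(4)] $e(\fa\fb)^{1/n}\le e(\fa)^{1/n}+e(\fb)^{1/n}$.
\end{enumerate}
\end{lem}

The next estimate will count the points in our construction.

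\begin{lem}\label{colength}
For every rational $s>0$ we have $\ell(\fa_s)\ge s^ne(\fa)/n!$.
\end{lem}

\begin{proof}
Write $s=p/q$ with $p,q$ positive integers. Then
$(\fa_s)^q\subset\fa_p=\overline{\fa^p}$, so $q^ne(\fa_s)\ge p^ne(\fa)$. Now
apply Lemma \ref{facts} (3) to $\fa_s$.
\end{proof}

The following two lemmas are standard.

\begin{lem}\label{tjurina}
The ideal $(f)+J(f)$ has multiplicity $\mu(f)$.
\end{lem}

\begin{proof}
Along an arc $\gamma$ we have
$(f\circ\gamma)'=\sum_i(\partial_if\circ\gamma)\gamma_i'$ and
$f(\gamma(0))=0$. Hence $\ord\gamma^*f>\ord\gamma^*J(f)$. So
$f\in\overline{J(f)}$, and Lemma \ref{facts} (2) applies.
\end{proof}

\begin{lem}\label{zeros}
Let $G_1(x,\lambda),\dots,G_N(x,\lambda)$ be holomorphic near
$(0,0)\in\CC^n\times\CC^m$. Suppose that the $G_i(x,0)$ generate an ideal of
finite colength $b$ in $\OO$. Then there is a neighbourhood of $0\in\CC^n$ in
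which, for all small $\lambda$, the functions $G_i(\cdot,\lambda)$ have at most
$b$ common zeros.
\end{lem}

\begin{proof}
The case $b=0$ is clear. Otherwise, by the Weierstrass finiteness theorem, a
small representative of the space defined by the $G_i$ is finite over the
$\lambda$-space. By Nakayama's lemma, the direct image of its structure sheaf
is generated by $b$ sections near $\lambda=0$. So the nearby fibres have length
at most $b$.
\end{proof}

To produce points of type $g$, it is enough to put jets into the closed set
$\Sigma_g$.

\begin{lem}\label{perturb}
Let $D$ be fixed. Suppose that for all small $t>0$ we are given $h_t\in P_D$
and distinct points $p_1(t),\dots,p_k(t)$ such that $h_t\to0$, $p_l(t)\to0$ and
\[
j^r(f-h_t)(p_l(t))\in\Sigma_g\qquad(1\le l\le k).
\]
Then $\delta_g(f)\ge k$.
\end{lem}

\begin{proof}
We may assume $D\ge k(r+1)$. Then, for each $t$, the linear map
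$P_D\to(P_r)^k$ which takes the $r$-jets at the points $p_l(t)$ is surjective,
hence open. Thus we can change $h_t$ by less than $t$ so that all $k$ jets lie
in the contact orbit of $g$. By determinacy, $\{f-h_t=0\}$ now has type $g$ at
every $p_l(t)$. Finally, the family $\{f-h=0\}$, $h\in P_D$, is induced near
$(x,h)=(0,0)$ from the semiuniversal deformation.
\end{proof}

\section{\bf Interpolation at colliding points; the proof of Theorem \ref{Th3}}

In view of Theorem \ref{Th2}, we allow several centres. Let $T\subset\CC^n$ be
a non-empty finite set. For each $x\in T$ let $\fa^{(x)}$ be an ideal of
$\OO_{\CC^n,x}$ which is primary to the maximal ideal. Choose a log resolution
of each $\fa^{(x)}$ as in \S2, and denote all of them by $\pi$. For a
polynomial $h$ put
\[
\nu(h)=\min_j\frac{\ord_{E_j}(h\circ\pi)}{a_j},
\]
where $E_j$ now runs through the divisors over all the points of $T$. For a
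vector space $V$ of polynomials, $V_{\ge\sigma}$ and $V_{>\sigma}$ denote the
subspaces on which $\nu\ge\sigma$ and $\nu>\sigma$, respectively.

The following proposition is the main step.

\begin{prop}\label{lagrange}
Let $V=P_m$ and $s>0$, and put $k=\dim V/V_{\ge s}$. Then there are a number
$\sigma\in[0,s)$ and, for all small $t>0$, distinct points
$p_1(t),\dots,p_k(t)\in\CC^n$ and polynomials $L_{1,t},\dots,L_{k,t}\in V$ with
the following properties.
\begin{enumerate}
\item[\rm(1)] Each $p_l(t)$ tends to a point $x\in T$, and
$\varphi(p_l(t))=O(t)$ for every $\varphi\in\fa^{(x)}$.
\item[\rm(2)] $L_{l,t}(p_l(t))=1$, and $L_{l,t}(p_i(t))=0$ for $i\ne l$.
\item[\rm(3)] $\|L_{l,t}\|=O(t^{-\sigma})$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $j$ choose coordinates $(u,z)$ at a general point of $E_j$, such that
$E_j=\{u=0\}$ and $z$ ranges over a polydisc $U_j\subset\CC^{n-1}$. Let
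\[
\Omega=\bigsqcup_j\ \CC^*\times U_j .
\]
To a point $\omega=(u,z)$ of the $j$-th piece we attach the path
\[
p_\omega(t)=\pi(t^{1/a_j}u,z),
\]
defined for small $t>0$. It tends to the point $x\in T$ below $E_j$. Elements
of $\fa^{(x)}$ vanish to order at least $a_j$ along $E_j$, so every such path
satisfies (1).

For $h\in V_{\ge\tau}$ define a function on $\Omega$ by
\[
[h]_\tau(\omega)=\lim_{t\to0}t^{-\tau}h(p_\omega(t)).
\]
To compute the limit for $h\ne0$, write $h\circ\pi=u^b\,\widetilde h(u,z)$ in
the $j$-th chart, with $\widetilde h(0,z)\not\equiv0$. Then $b\ge\tau a_j$. On
the $j$-th piece the limit equals $u^b\,\widetilde h(0,z)$ if $b=\tau a_j$, and
is zero if $b>\tau a_j$. Therefore the linear map $h\mapsto[h]_\tau$ has kernel
$V_{>\tau}$. Moreover, let $\theta:\Omega\to\Omega$ be given on the $j$-th
piece by $(u,z)\mapsto(2^{1/a_j}u,z)$. Then
\begin{equation}\label{weight}
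[h]_\tau\circ\theta=2^\tau[h]_\tau .
\end{equation}

Choose a basis of each non-zero quotient $V_{\ge\tau}/V_{>\tau}$ with
$0\le\tau<s$, and lift these bases to $V$. Since $V=V_{\ge0}$, we obtain exactly
$k$ polynomials $h_1,\dots,h_k$. Put $\sigma_i=\nu(h_i)$ and
$\sigma=\max_i\sigma_i<s$. The $k$ functions $[h_i]_{\sigma_i}$ are linearly
independent. Indeed, those with the same $\sigma_i$ are independent by the
description of the kernel. Those with different $\sigma_i$ lie in different
eigenspaces of composition with $\theta$, by \eqref{weight}.

Consequently there are $\omega_1,\dots,\omega_k\in\Omega$ for which the matrix
$\bigl([h_i]_{\sigma_i}(\omega_l)\bigr)_{i,l}$ is invertible. Put
$p_l(t)=p_{\omega_l}(t)$. The matrix
\[
M(t)=\bigl(t^{-\sigma_i}h_i(p_l(t))\bigr)_{i,l}
\]
converges to that invertible matrix. So $M(t)^{-1}$ exists and is bounded for
small $t$. The polynomials
\[
L_{l,t}=\sum_{i=1}^k\bigl(M(t)^{-1}\bigr)_{l,i}\;t^{-\sigma_i}h_i
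\]
satisfy (2) and (3). By (2), the points are distinct.
\end{proof}

We pass from values to jets by the classical Hermite polynomials.

\begin{lem}\label{hermite}
In the situation of Proposition \ref{lagrange}, let $r\ge1$. Suppose that
$q_{1,t},\dots,q_{k,t}\in P_r$ satisfy $\|q_{l,t}\|=O(t^{(2r+1)s})$. Then there
are polynomials $h_t$ of degree at most $(2r+1)m+r$ such that $h_t\to0$ and
\[
j^rh_t(p_l(t))=q_{l,t}\qquad(1\le l\le k).
\]
\end{lem}

\begin{proof}
Let
\[
\Phi(w)=\int_0^wv^r(1-v)^r\,dv\Big/\int_0^1v^r(1-v)^r\,dv .
\]
This polynomial has degree $2r+1$. It is divisible by $w^{r+1}$, and $\Phi-1$
is divisible by $(w-1)^{r+1}$. So $\Phi(L_{l,t})$ has $r$-jet $1$ at $p_l(t)$
and $r$-jet $0$ at the other points. Thus
\[
h_t(x)=\sum_{l=1}^k q_{l,t}\bigl(x-p_l(t)\bigr)\,\Phi\bigl(L_{l,t}(x)\bigr)
\]
has the required jets and degree. The points $p_l(t)$ stay bounded, and
$\|\Phi(L_{l,t})\|=O(t^{-(2r+1)\sigma})$. Hence
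$\|h_t\|=O(t^{(2r+1)(s-\sigma)})$. This tends to zero because $\sigma<s$.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{Th3}}
\end{setup}

Put $\fa=\fa_g(f)$. Let $F(x,\lambda)=F_\lambda(x)$ define the semiuniversal
deformation of $\{f=0\}$. Points of type $g$ on $\{F_\lambda=0\}$ are common
zeros of the functions $Q_i(j^rF_\lambda(x))$. So $\delta_g(f)\le\ell(\fa)$ by
Lemma \ref{zeros}.

For the lower bound we prove the stronger inequality
\begin{equation}\label{strong}
\delta_g(f)\ge c_g\,e(\fa).
\end{equation}
By the \L ojasiewicz inequality \cite[\S6]{BM}, there are a rational number
$\eta\in(0,1]$ and a constant $C$ such that
\begin{equation}\label{loj}
\dist(q,\Sigma_g)\le C\max_i|Q_i(q)|^\eta
\end{equation}
on the closed unit ball of $P_r$. Since $\Sigma_g$ is a cone and the $Q_i$ are
homogeneous, \eqref{loj} holds on any bounded subset of $P_r$ with the same
$\eta$ and a larger $C$. Put
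\[
s=\frac{\eta}{2r+1},\qquad c_g=\frac{s^n}{n!}.
\]
These numbers do not depend on $f$.

We may assume $\fa\ne\OO$. Take $m$ so large that $P_m\to\OO/\fa_s$ is
surjective, and apply Proposition \ref{lagrange} with $T=\{0\}$. By Lemma
\ref{colength}, the number of points is $k=\ell(\fa_s)\ge c_g\,e(\fa)$.

The jets $j^rf(p_l(t))$ stay bounded, and $Q_i(j^rf(p_l(t)))=O(t)$. By
\eqref{loj} there are $q_{l,t}\in P_r$ with
\[
\|q_{l,t}\|=O(t^\eta),\qquad j^rf(p_l(t))-q_{l,t}\in\Sigma_g .
\]
Lemma \ref{hermite} gives polynomials $h_t\to0$ of bounded degree with
$j^r(f-h_t)(p_l(t))\in\Sigma_g$ for all $l$. So $\delta_g(f)\ge k$ by Lemma
\ref{perturb}. This proves \eqref{strong}. Since $e(\fa)\ge\ell(\fa)$, Theorem
\ref{Th3} follows. \qed

\section{\bf Singularities of corank at most one; the proof of Theorem \ref{Th4}}

We compare $\fa_{A_j}(f)$ with the Jacobian ideal. The argument follows the one
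used by Binyamini and Novikov \cite[\S4]{BN} for their multiplicity operators:
subtract the Taylor data along an arc, and then use the Minkowski inequality.

\begin{lem}\label{Aj}
We have $\fm^j\,\fa_{A_j}(f)\subset\overline{J(f)}$.
\end{lem}

\begin{proof}
Put $\fa=\fa_{A_j}(f)$. We check the arc criterion of Lemma \ref{facts} (1).
Let $\gamma(v)$ be a non-constant arc through $0$. After permuting the
coordinates and changing the parameter, its first component is $v^m$ and the
others have order at least $m$. Put $\rho=\ord\gamma^*J(f)/m$. We must show
\begin{equation}\label{arc}
\ord\gamma^*\fa\ge m(\rho-j),
\end{equation}
and so we may assume $\rho>j$.

Write $x=x_1$ and $y=(y_2,\dots,y_n)=(x_2,\dots,x_n)$. Near a point
$p=\gamma(v)$ with $v\ne0$ small, the arc is a graph $y=\psi(x)$. The
components of $\psi$ are branches of convergent Puiseux series of order at
least $1$. Put
\[
a(x)=f(x,\psi(x)),\qquad b_i(x)=\partial_{y_i}f(x,\psi(x)).
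\]
As Puiseux series in $x$, the $b_i$ have order at least $\rho$. The same holds
for $a'=\partial_xf(x,\psi(x))+\sum b_i\psi_i'$, so $a$ has order at least
$\rho+1$. Consider the holomorphic germ at $p$
\[
R(x,y)=a(x)+\sum_ib_i(x)\bigl(y_i-\psi_i(x)\bigr).
\]
It is affine linear in $y$. On the graph,
\[
\partial_x^lR=a^{(l)}-\sum_i\sum_{c<l}\binom lc b_i^{(c)}\psi_i^{(l-c)},
\qquad
\partial_x^l\partial_{y_i}R=b_i^{(l)}.
\]
Differentiation lowers the order of a Puiseux series by at most $1$. These
expressions therefore have order at least $\rho+1-l$ and $\rho-l$,
respectively. Hence
\begin{equation}\label{smallR}
\|j^{j+1}R(p)\|=O\bigl(|v|^{m(\rho-j)}\bigr)\qquad(v\to0).
\end{equation}

Use $\xi=x-x(p)$ and $w_i=y_i-\psi_i(x)$ as coordinates at $p$. By
construction $f-R\in(w_2,\dots,w_n)^2$. For all but finitely many
$\varepsilon\ne0$, the germ
\[
f-R+\varepsilon\bigl(\xi^{j+1}+w_2^2+\dots+w_n^2\bigr)
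\]
has non-degenerate Hessian in the variables $w$. Its $w$-derivatives vanish on
$\{w=0\}$, and its restriction to $\{w=0\}$ is $\varepsilon\xi^{j+1}$. By the
Morse lemma with a parameter it has type $A_j$. Letting $\varepsilon\to0$, we
get $j^{j+1}(f-R)(p)\in\Sigma_{A_j}$.

Together with \eqref{smallR}, this shows that
$Q(j^{j+1}f(\gamma(v)))=O(|v|^{m(\rho-j)})$ for every polynomial $Q$ vanishing
on $\Sigma_{A_j}$. This is \eqref{arc}.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{Th4}}
\end{setup}

Put $\fa=\fa_{A_j}(f)$ and $\mu=\mu(f)$, and suppose $\mu>j^n$. By Lemma
\ref{Aj} we have $\mu\le e(\fm^j\fa)$. Since $e(\fm^j)=j^n$, this forces
$\fa\ne\OO$. Lemma \ref{facts} (4) now gives $\mu^{1/n}\le j+e(\fa)^{1/n}$. As
$\mu\ge j^n+1$, inequality \eqref{strong} yields
\[
\delta_{A_j}(f)\ \ge\ c_{A_j}\bigl(\mu^{1/n}-j\bigr)^n
\ \ge\ c_{A_j}\Bigl(1-\frac{j}{(j^n+1)^{1/n}}\Bigr)^{n}\mu .
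\]
This proves the first assertion.

If $g$ is not of type $A_j$ for any $j$, its Hessian has rank at most $n-2$.
For $f$ of type $A_\mu$, every small perturbation of $f$ has Hessian of rank at
least $n-1$ near $0$. So $\delta_g(f)=0$ for all $\mu$. \qed

\section{\bf General homogeneous singularities}

The examples in this section account for the factor $n!$ in Theorem \ref{Th1}.

\begin{prop}\label{general}
Let $f$ be a general form of degree $d\ge2$ in $n$ variables. Then
\[
\delta(f)\le\binom{d+n-1}{n}.
\]
\end{prop}

\begin{proof}
Let $H$ be the space of forms of degree $d$. Put
$b=\ell(\fm^d)=\binom{d+n-1}{n}$ and $k=b+1$. Let
$\NN\subset P_{nd}\times(\CC^n)^k$ be the locally closed set of all
$(F,p_1,\dots,p_k)$ such that the $p_i$ are distinct and
\[
F(p_i)=0,\qquad dF(p_i)=0\qquad(1\le i\le k).
\]
If $f\in H$ has an isolated critical point, then $\OO/J(f)$ is spanned by
$P_{n(d-2)}$. So the semiuniversal deformation of $\{f=0\}$ can be defined by
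polynomials in $P_{nd}$. If moreover $\delta(f)\ge k$, then
$(f,0)\in\overline{\NN}$. The latter condition on $f$ is Zariski closed. It is
therefore enough to exclude the inclusion $H\times\{0\}\subset\overline{\NN}$.

Suppose that this inclusion holds. Since $k\ge2$, the set $H\times\{0\}$ is
disjoint from $\NN$. Choose an irreducible subvariety
$W\subset\overline{\NN}$ of dimension $\dim H+1$ which contains $H\times\{0\}$
and meets $\NN$. Let $W'$ be its normalization, and let $H'\subset W'$ be a
prime divisor mapping onto $H\times\{0\}$. Near a general point of $H'$, both
$W'$ and $H'$ are smooth, $H'\to H$ is a local isomorphism, and
$W'\setminus H'$ maps to $\NN$.

Local coordinates at this point give holomorphic maps
\[
F_{f,\lambda}\in P_{nd},\qquad p_i(f,\lambda)\in\CC^n,
\]
where $f$ ranges over an open subset of $H$ and $\lambda$ over a small disc.
They satisfy $F_{f,0}=f$ and $p_i(f,0)=0$, and they define points of $\NN$ for
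$\lambda\ne0$.

Fix $f$ in this open set. For $G\in H$, let $G_\lambda\in P_{nd}$ be the
derivative of $F_{f,\lambda}$ with respect to $f$ in the direction $G$. Then
$G_0=G$. Differentiate the identity $F_{f,\lambda}(p_i(f,\lambda))=0$ in the
same direction. The term coming from the motion of $p_i$ vanishes, because
$p_i$ is a critical point of $F_{f,\lambda}$. Hence
\[
G_\lambda(p_i(f,\lambda))=0\qquad(1\le i\le k).
\]
Let $G$ run through a basis of $H$. At $\lambda=0$ the functions $G_\lambda$
generate $\fm^d$, which has colength $b$. For $\lambda\ne0$ they have $b+1$
distinct common zeros, which tend to $0$ with $\lambda$. This contradicts Lemma
\ref{zeros}.
\end{proof}

\section{\bf Proofs of Theorems \ref{Th1} and \ref{Th2}}

For nodes only the $1$-jets have to be corrected, and no \L ojasiewicz exponent
is needed.

\begin{setup}{\bf Proof of Theorem \ref{Th1}}
\end{setup}

(1) Applying Lemma \ref{zeros} to the partial derivatives of a deformation of
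$f$, we get $\delta(f)\le\mu(f)$.

For the lower bound put $\fa=(f)+J(f)$ and $s=1/3$. Take $m$ so large that
$P_m\to\OO/\fa_s$ is surjective. Proposition \ref{lagrange}, with $T=\{0\}$,
gives $k=\ell(\fa_s)$ distinct points $p_l(t)\to0$ such that
$\|j^1f(p_l(t))\|=O(t)$. By Lemmas \ref{colength} and \ref{tjurina},
\[
k\ge\frac{\mu(f)}{3^n\,n!}.
\]
Apply Lemma \ref{hermite} with $r=1$ and $q_{l,t}=j^1f(p_l(t))$. We obtain
polynomials $h_t\to0$ of bounded degree such that $f-h_t$ has zero $1$-jet at
every $p_l(t)$. Its $2$-jets there are quadratic forms, and $\Sigma_{A_1}$ is
the space of all quadratic forms. So $\delta(f)\ge k$ by Lemma \ref{perturb}.

(2) A general form of degree $d$ has Milnor number $(d-1)^n$. By Proposition
\ref{general},
\[
c\le\binom{d+n-1}{n}\Big/(d-1)^n
\]
for all $d\ge2$. The right-hand side tends to $1/n!$. \qed

\begin{setup}{\bf Proof of Theorem \ref{Th2}}
\end{setup}

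The singular points of a hypersurface close to $X$ lie close to $\Sing X$.
Thus $\delta_X\le\mu(X)$ follows from Lemma \ref{zeros}. For the lower bound we
may assume that $X$ is singular, so that its degree $d$ is at least $2$. We
must keep the interpolating polynomials within degree $d$.

Take as hyperplane at infinity one which avoids $\Sing X$ and meets $X$
transversally. Let $f\in P_d$ be the affine equation of $X$. The partial
derivatives of the leading form of $f$ are a regular sequence of forms of
degree $d-1$. The ideal they generate contains all forms of degree greater than
$n(d-2)$. It follows that every polynomial is congruent modulo
$(\partial_1f,\dots,\partial_nf)$ to one of degree at most $n(d-2)$.

We use the setting of \S3 with $T=\Sing X$ and
$\fa^{(x)}=(f,\partial_1f,\dots,\partial_nf)\,\OO_{\CC^n,x}$. Let
\[
\fb=\{h\in\CC[x_1,\dots,x_n]\mid\nu(h)\ge1/3\}.
\]
This ideal contains the $\partial_if$. Fix a monomial order which refines the
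degree. Let $S\subset\mathbb Z_{\ge0}^n$ be the set of exponents of the
monomials outside the initial ideal of $\fb$. These monomials form a basis
modulo $\fb$. By the Chinese remainder theorem and Lemmas \ref{colength} and
\ref{tjurina},
\[
|S|=\sum_{x\in T}\ell\bigl(\fa^{(x)}_{1/3}\bigr)\ge\frac{\mu(X)}{3^n\,n!}.
\]
By the preceding paragraph, all elements of $S$ have degree at most $n(d-2)$.

Put $m=\lfloor(d-2)/3\rfloor$. The set $S$ is closed under lowering
coordinates. So the map
\[
(\alpha_1,\dots,\alpha_n)\longmapsto
\Bigl(\Bigl\lfloor\frac{\alpha_1}{3n}\Bigr\rfloor,\dots,
\Bigl\lfloor\frac{\alpha_n}{3n}\Bigr\rfloor\Bigr)
\]
sends $S$ into the set of its elements of degree at most $m$. Its fibres have
at most $(3n)^n$ elements. Therefore
\[
k:=\dim P_m/(P_m\cap\fb)\ \ge\ \frac{|S|}{(3n)^n}\ \ge\
\frac{\mu(X)}{(9n)^n\,n!}.
\]

Apply Proposition \ref{lagrange} with this $m$ and $s=1/3$. Then apply Lemma
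\ref{hermite} with $r=1$ and $q_{l,t}=j^1f(p_l(t))$. We obtain sets $Z_t$ of
$k$ points and polynomials $h_t\to0$ of degree at most $3m+1<d$, such that
$f-h_t$ and its differential vanish on $Z_t$. Let $X_t\subset\PP^n$ be the
hypersurface of degree $d$ defined by $f-h_t$. Then $X_t\to X$.

Fix $t$, and let $\mathcal I$ be the ideal sheaf of $Z_t$ in $\PP^n$. By
Proposition \ref{lagrange} (2), the set $Z_t$ imposes independent conditions on
forms of degree $m$. Thus $\mathcal I$ is $(m+1)$-regular in the sense of
Castelnuovo--Mumford, and $\mathcal I(m+1)$ is globally generated. Since
$2m+2\le d$, the sheaf $\mathcal I^2(d)$ is globally generated as well. A
general member of $|\mathcal I^2(d)|$ therefore has a node at each point of
$Z_t$, and it is smooth elsewhere by Bertini's theorem.

The hypersurface $X_t$ belongs to this linear system. So it lies in the closure
of the locus of hypersurfaces of degree $d$ with $k$ nodes and no other
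singularities. Letting $t\to0$, we see that $X$ lies in the same closure. Hence
$\delta_X\ge k$, which proves Theorem \ref{Th2}. \qed

\begin{thebibliography}{GLS}

\bibitem[BM]{BM} E. Bierstone and P. D. Milman,
{\it Semianalytic and subanalytic sets},
Publ. Math. IH\'ES {\bf 67} (1988), 5--42.

\bibitem[BN]{BN} G. Binyamini and D. Novikov,
{\it Multiplicity operators},
Israel J. Math. {\bf 210} (2015), 101--124; arXiv:1309.1868.

\bibitem[Ch]{Ch} S. V. Chmutov,
{\it Examples of projective surfaces with many singularities},
J. Algebraic Geom. {\bf 1} (1992), 191--196.

\bibitem[CG]{CG} C. Ciliberto and C. Galati,
{\it On nodal deformations of singular surfaces in $\PP^3$},
arXiv:2602.09177.

\bibitem[GLS]{GLS} G.-M. Greuel, C. Lossen and E. Shustin,
{\it Introduction to singularities and deformations},
Springer, 2007.

\bibitem[HS]{HS} C. Huneke and I. Swanson,
{\it Integral closure of ideals, rings, and modules},
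London Math. Soc. Lecture Note Ser. 336, Cambridge Univ. Press, 2006.

\bibitem[Kl]{Kl} R. Kloosterman,
{\it Nodal deformations of hypersurfaces with an ordinary $m$-fold point},
arXiv:2609.18313.

\bibitem[Le]{Le} C. Lech,
{\it Note on multiplicities of ideals},
Ark. Mat. {\bf 4} (1960), 63--86.

\bibitem[LT]{LT} M. Lejeune-Jalabert and B. Teissier,
{\it Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e},
Ann. Fac. Sci. Toulouse Math. (6) {\bf 17} (2008), 781--859.

\bibitem[Mi]{Mi} J. Milnor,
{\it Singular points of complex hypersurfaces},
Ann. of Math. Studies 61, Princeton Univ. Press, 1968.

\bibitem[RS]{RS} D. Rees and R. Y. Sharp,
{\it On a theorem of B. Teissier on multiplicities of ideals in local rings},
J. London Math. Soc. (2) {\bf 18} (1978), 449--463.

\bibitem[Sh]{Sh} E. Shustin,
{\it Lower deformations of isolated hypersurface singularities},
St. Petersburg Math. J. {\bf 11} (2000), 883--908.

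\bibitem[St]{St} J. H. M. Steenbrink,
{\it Semicontinuity of the singularity spectrum},
Invent. Math. {\bf 79} (1985), 557--565.

\bibitem[Te]{Te} B. Teissier,
{\it The hunting of invariants in the geometry of discriminants},
in: Real and complex singularities (Oslo, 1976),
Sijthoff and Noordhoff, 1977, 565--678.

\bibitem[Va]{Va} A. N. Varchenko,
{\it Semicontinuity of the spectrum and an upper bound for the number of
singular points of a projective hypersurface},
Dokl. Akad. Nauk SSSR {\bf 270} (1983), 1294--1297.

\end{thebibliography}

\end{document}
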